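\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\wh}[1]{{\widehat{#1}}}
\newcommand{\HD}{{\mathsf{HD}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability and nonlinear elliptic equations]{Rectifiability and removable singularities for Lipschitz solutions of nonlinear elliptic equations}
\author{Claude}
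\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, $n\geq1$, and let $u$ be a function in $\R^{n+1}$ whose $p$-Laplacian is a signed Radon measure $\mu$. We prove that the points where
\begin{itemize}
\item[(a)] $u$ is pointwise Lipschitz, and
\item[(b)] $|\mu|$ has positive upper $n$-dimensional density
\end{itemize}
form an $n$-rectifiable set. The same is true for a large class of variational equations. We then obtain the nonlinear version of Vitushkin's conjecture in all dimensions: a compact set of finite $\HH^n$ measure is removable for Lipschitz $p$-harmonic functions, or for Lipschitz solutions of the minimal surface equation, if and only if it is purely $n$-unrectifiable. We also solve the one-phase problem for $p$-harmonic measure in arbitrary domains. For $p=2$ this gives a new proof of the removability theorem of David--Mattila and Nazarov--Tolsa--Volberg which uses no $Tb$ theorem.
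\end{abstract}

\maketitle

\tableofcontents

% ***************************************************************************

\section{Introduction}

A compact set $E\subset\R^{n+1}$ with $\HH^n(E)<\infty$ is removable for Lipschitz harmonic functions if and only if it is purely $n$-unrectifiable. This companion of David's solution of Vitushkin's conjecture \cite{Da} is due to David and Mattila \cite{DM} for $n=1$ and to Nazarov, Tolsa and Volberg \cite{NTV2} for $n\geq2$. Its proof has three parts. A non-homogeneous $Tb$ theorem produces a measure on $E$ with $L^2$ bounded Riesz transform, the theorem of Eiderman, Nazarov and Volberg \cite{ENV} excludes vanishing lower density, and the solution of the David--Semmes problem \cite{NTV1} yields rectifiability. Each part relies on the linearity of the Laplacian. In this paper we prove the theorem for nonlinear equations, in every dimension, by a different method.

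We begin by describing the equations. Let $1<p<\infty$, and let $\Phi\in C^1(\R^{n+1})\cap C^\infty(\R^{n+1}\setminus\{0\})$ satisfy $\Phi(0)=0$, $\nabla\Phi(0)=0$ and
\begin{equation}\label{eqphi}
C^{-1}|\zeta|^{p-2}I\leq D^2\Phi(\zeta)\leq C|\zeta|^{p-2}I\quad\mbox{ for all $\zeta\neq0$.}
\end{equation}
We put $A=\nabla\Phi$, and for $u\in W^{1,p}_{loc}$ we consider the distribution
$$\mu_u=\dv A(\nabla u).$$
We call $u$ a \emph{solution} if $\mu_u=0$. For $\Phi(\zeta)=|\zeta|^p/p$, the solutions are the $p$-harmonic functions. We say that $x$ is a \emph{Lipschitz point} of $u$ if
$$\limsup_{r\to0}\frac1r\osc_{B(x,r)}u<\infty,$$
where $\osc$ is the essential oscillation. The upper density of a measure $\nu$ at $x$ is $\Theta^{n,*}(x,\nu)=\limsup_{r\to0}(2r)^{-n}\nu(B(x,r))$.

We can now state the main result.

\begin{theorem}\label{teo1}
Let $n\geq1$ and let $\Phi$ satisfy \eqref{eqphi}. Let $U\subset\R^{n+1}$ be open and let $u\in W^{1,p}_{loc}(U)$ be such that $\mu_u$ is a signed Radon measure. Then the set
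$$\Sigma(u)=\bigl\{x\in U:\mbox{$x$ is a Lipschitz point of $u$ and }\Theta^{n,*}(x,|\mu_u|)>0\bigr\}$$
is $n$-rectifiable.
\end{theorem}

Let us comment on the statement. There is no assumption on the sign of $\mu_u$, on its lower density, or on its flatness. If $u$ is Lipschitz, the theorem says that $\mu_u$ is the sum of an $n$-rectifiable measure and a measure which vanishes on all sets of finite $\HH^n$ measure. Nothing of this kind holds for general bounded vector fields, since every measure with growth of order $n$ is the divergence of such a field \cite{PT}. In the linear case, suppose that $\mu$ is compactly supported and has growth of order $n$. Then every point where the maximal Riesz transform of $\mu$ is finite is a Lipschitz point of the Newtonian potential of $\mu$, and so Theorem \ref{teo1} contains the rectifiability theorem of \cite{NTV2}.

The starting point of this work is a theorem of Girela-Sarri\'on and Tolsa \cite{GT}. Roughly, it states that if a measure with bounded Riesz transform is flat in a ball of high density, and its Riesz transform has small mean oscillation there, then a fixed portion of the measure lies on a uniformly rectifiable set. See \cite{DT} and \cite{To} for later developments, and \cite{PPT} for linear equations with variable coefficients. Our Main Lemma \ref{mainlemma} is a nonlinear statement of the same type. The Riesz transform is replaced by the density, with respect to $\mu_u$, of the divergence of the stress-energy tensor of $u$. The variational argument of \cite{ENV}, \cite{NTV1} and \cite{GT} has no evident nonlinear counterpart. Instead, we work at a place where the gradient of $u$ is almost extremal, and we use the maximum principle to show that it remains so down to scale zero on a large set.

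We turn to the applications. A compact set $E$ is \emph{removable for Lipschitz solutions} if, for every open set $U\supset E$, each Lipschitz function on $U$ which is a solution in $U\setminus E$ is a solution in $U$.

\begin{theorem}\label{teo2}
Let $n\geq 1$ and let $\Phi$ satisfy \eqref{eqphi}. A compact set $E\subset\R^{n+1}$ with $\HH^n(E)<\infty$ is removable for Lipschitz solutions if and only if it is purely $n$-unrectifiable. The same holds for every $\Phi\in C^\infty(\R^{n+1})$ with $D^2\Phi>0$, and in particular for the minimal surface equation.
\end{theorem}

Kilpel\"ainen and Zhong \cite{KZ} showed that, for $0<\alpha<1$, the sets removable for $\alpha$-H\"older $p$-harmonic functions are the null sets of the Hausdorff measure of dimension $n+1-p+\alpha(p-1)$. By Theorem \ref{teo2}, at the endpoint $\alpha=1$ size no longer decides the question. We know of no earlier result of this type for nonlinear equations when $n\geq2$. Both implications require new arguments, because for the Laplacian the non-removability of rectifiable sets is proved by duality (see \cite{Uy}, \cite{MP}).

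The second application concerns $p$-harmonic measure. Let $\Omega$ be an open set, $B$ a ball, and $u\geq0$ a $p$-harmonic function in $\Omega\cap B$ which vanishes on $\partial\Omega\cap B$ in the Sobolev sense. The extension of $u$ by zero has a $p$-subharmonic representative. Its $p$-Laplacian $\mu$ is the associated $p$-harmonic measure, and $u=0$ holds $\mu$-a.e.

\begin{theorem}\label{teo3}
Let $n\geq1$ and $1<p<\infty$. Let $u\geq0$ be $p$-subharmonic in an open subset of $\R^{n+1}$, let $\mu=\dv(|\nabla u|^{p-2}\nabla u)$, and suppose that $u=0$ holds $\mu$-a.e. If $E$ is a Borel set with $\HH^n(E)<\infty$ and $\mu|_E\ll\HH^n$, then $\mu|_E$ is $n$-rectifiable.
\end{theorem}

For harmonic measure this was proved in \cite{AHM}. For $p\neq2$, the closest earlier result that we know is due to Hofmann, Le, Martell and Nystr\"om \cite{HLMN}. They assume an AD-regular boundary and a weak $A_\infty$ condition, and they obtain uniform rectifiability. Theorem \ref{teo3} needs no regularity of the boundary.

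Our three theorems are qualitative and concern codimension one. We do not treat the removability of sets with infinite $\HH^n$ measure, which for the Laplacian is settled in \cite{DT}. For Riesz transforms of AD-regular measures in higher codimension, see the recent preprint \cite{OA}. An outline of the proof of Theorem \ref{teo1} is given in Section \ref{secscheme}.

% ***************************************************************************

\section{Preliminaries}

\subsection{Notation}

Constants denoted by $c$ or $C$, and those implicit in $\lesssim$ and $\approx$, may depend on $n$, on $\Phi$, and on the parameters which are declared to be fixed. Balls are open, $r(B)$ is the radius of $B$, and $B_r=B(0,r)$. We write $x=(x',x_{n+1})$ and $H=\{x_{n+1}=0\}$. For a Lipschitz function $u$ we set
$$u_{x,r}(y)=\frac{u(x+ry)-u(x)}r.$$
The measure associated with $u_{x,r}$ is $r^{-n}\mu_u(x+r\,\cdot)$. A \emph{blow-up} of $u$ at $x$ is a locally uniform limit of $u_{x,r_k}$ with $r_k\to0$. Once a vector $\xi$ has been fixed, we denote
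$$\beta_u(B)=\frac1{r(B)}\osc_{x\in B}\bigl(u(x)-\xi\cdot x\bigr).$$

\subsection{Densities and rectifiability}\label{secdens}

A set is $n$-rectifiable if $\HH^n$-almost all of it is covered by countably many Lipschitz images of $\R^n$. It is purely $n$-unrectifiable if it meets each such image in an $\HH^n$-null set. A measure is $n$-rectifiable if it is absolutely continuous with respect to $\HH^n$ restricted to an $n$-rectifiable set.

Let $\nu$ be a Radon measure. We will use the following facts from \cite[Chapter 6]{Ma}. The set $\{\Theta^{n,*}(\cdot,\nu)>0\}$ has $\sigma$-finite $\HH^n$ measure, and $\Theta^{n,*}(\cdot,\nu)<\infty$ holds $\HH^n$-a.e. On $\{0<\Theta^{n,*}(\cdot,\nu)<\infty\}$, the measures $\nu$ and $\HH^n$ have the same null sets. If $\HH^n(E)<\infty$, then $\Theta^{n,*}(\cdot,\nu)>0$ at $\nu$-a.e.\ point of $E$. If $\nu$ is absolutely continuous with respect to Lebesgue measure, then $\Theta^{n,*}(\cdot,\nu)=0$ holds $\HH^n$-a.e.

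\begin{lemma}\label{lemcover}
Let $U$ be open and $E\subset U$ compact, with $\HH^n(E)<\infty$. Let $V$ be a bounded vector field such that $\dv V=g$ in $U\setminus E$, where $g\in L^1(U)$. Then $\dv V=g+f\,\HH^n|_E$ in $U$, for some bounded function $f$.
\end{lemma}

\begin{proof}
Let $\vphi\in C_c^\infty(U)$ and $E'=E\cap\supp\vphi$. Covering $E'$ by small balls, we find Lipschitz functions $0\leq\chi_k\leq1$ which equal $1$ near $E'$, tend to $0$ in measure, and satisfy $\limsup\|\nabla\chi_k\|_1\lesssim\HH^n(E')$. Splitting $\vphi=\vphi\chi_k+\vphi(1-\chi_k)$ and letting $k\to\infty$ gives $|\langle\dv V-g,\vphi\rangle|\lesssim\|V\|_\infty\|\vphi\|_\infty\HH^n(E')$.
\end{proof}

\subsection{The equation}

From \eqref{eqphi} we get $|A(\zeta)|\lesssim|\zeta|^{p-1}$ and
\begin{equation}\label{eqmon}
(A(\zeta)-A(\zeta'))\cdot(\zeta-\zeta')\gtrsim(|\zeta|+|\zeta'|)^{p-2}|\zeta-\zeta'|^2.
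\end{equation}
So the Dirichlet problem is solvable and the comparison principle holds. If $u\in W^{1,p}(B)$ and $\mu_u$ is a measure, then by approximation
\begin{equation}\label{eqtest}
\biggl|\int_BA(\nabla u)\cdot\nabla z\biggr|\leq\|z\|_\infty\,|\mu_u|(B)\quad\mbox{ for all $z\in W_0^{1,p}(B)\cap L^\infty(B)$.}
\end{equation}
We will use the interior regularity theorem \cite{Tk}: if $\osc_{B_1}h+\|\mu_h\|_{L^\infty(B_1)}\leq N$, then, for some $\alpha>0$,
\begin{equation}\label{eqreg}
\|\nabla h\|_{C^\alpha(B_\rho)}\leq C(N,\rho)\quad\mbox{ for $\rho<1$.}
\end{equation}
By scaling, Lipschitz solutions in $\R^{n+1}$ are affine. Near a point where its gradient does not vanish, a solution $h$ is smooth and its derivatives are annihilated by $\dv(D^2\Phi(\nabla h)\nabla\,\cdot)$.

The next compactness result is due to Boccardo and Murat \cite[Theorem 2.1]{BM}.

\begin{lemma}\label{lemcomp}
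Let $\{u_k\}$ be bounded in $W^{1,p}(B)$ and converge to $v$ in $L^1(B)$. Suppose that $\sup_k|\mu_{u_k}|(B)<\infty$. Then $\nabla u_k\to\nabla v$ in measure, and consequently $\mu_{u_k}\to\mu_v$ weakly.
\end{lemma}

We also need two forms of the maximum principle.

\begin{lemma}\label{lemmax}
Let $h$ be a solution in a connected open set, with $|\nabla h-a|\leq M$ for some $a\in\R^{n+1}$. Let $\xi\neq0$ satisfy $|\xi-a|=M$. If $\nabla h=\xi$ at one point, then $\nabla h\equiv\xi$.
\end{lemma}

\begin{proof}
The set $\{\nabla h=\xi\}$ is relatively closed, and it is the set where $(\xi-a)\cdot\nabla h$ attains its maximum. By the strong maximum principle for the linearized operator, it is also open.
\end{proof}

\begin{lemma}\label{lemhopf}
Let $B'\Subset B$ be concentric balls, $\ell$ an affine function, and $v$ a Lipschitz function with $\mu_v\geq0$ in $B$. If $v\leq\ell$ in $B$ and $v\leq\ell-s_0$ in $B'$, with $s_0>0$, then $v\leq\ell-s\dist(\cdot,\partial B)$ in $B$. Here $s>0$ depends only on $s_0$, $\nabla\ell$ and the two radii.
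\end{lemma}

\begin{proof}
Let $B=B_r$ and $\psi(x)=\ell(x)-s(|x|^{-k}-r^{-k})$. For $s$ small, $\nabla\psi$ does not vanish in $\overline B\setminus B'$, whether or not $\nabla\ell=0$. The eigenvalues of $D^2\Phi$ are comparable to each other, so $\mu_\psi\leq0$ there if $k$ has been chosen large. Now compare $v$ with $\psi$ in this annulus.
\end{proof}

\subsection{The Riesz field}

The stress-energy tensor of $\Phi$ is the matrix
$$T(\zeta)=\Phi(\zeta)I-\zeta\otimes A(\zeta).$$
For smooth $w$ with $\nabla w\neq0$, taking the divergence row by row gives Noether's identity
\begin{equation}\label{eqnoether}
\dv T(\nabla w)=-\mu_w\,\nabla w.
\end{equation}
This allows us to assign a value to the gradient of a Lipschitz function $\mu_u$-a.e.

\begin{lemma}\label{lemriesz}
Let $u$ be $L$-Lipschitz and suppose that $\mu_u$ is a measure. Then there is a Borel vector field $\RR_u$, with $|\RR_u|\leq L$, such that $\dv T(\nabla u)=-\RR_u\,\mu_u$.
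\end{lemma}

\begin{proof}
Let $X$ be a smooth compactly supported vector field. Put $u_t(x)=u(x+tX(x))$ and $I(t)=\int(\Phi(\nabla u_t)-\Phi(\nabla u))$. A change of variables shows that $I$ is differentiable at $0$, with $I'(0)=-\int T(\nabla u):DX$. By convexity,
$$I(t)\geq\int A(\nabla u)\cdot\nabla(u_t-u)=-\int(u_t-u)\,d\mu_u\geq-L|t|\int|X|\,d|\mu_u|.$$
Since $t$ may have either sign, $|I'(0)|\leq L\int|X|\,d|\mu_u|$.
\end{proof}

We call $\RR_u$ the \emph{Riesz field} of $u$. If $\Phi(\zeta)=|\zeta|^2/2$ and $u$ is the Newtonian potential of $\mu$, then it is a constant multiple of the weakly defined Riesz transform of $\mu$. For $q\in\R^{n+1}$ and a ball $B$, we set
$$\alpha_u(B,q)=\frac1{|\mu_u|(B)}\biggl(\mu_u^-(B)+\int_B|\RR_u-q|\,d|\mu_u|\biggr),$$
with $\alpha_u(B,q)=0$ if $|\mu_u|(B)=0$. Here $\mu_u^-$ is the negative part of $\mu_u$.

\subsection{Scheme of the proof of Theorem \ref{teo1}}\label{secscheme}

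Most of the paper deals with a Lipschitz function $u$. In Section \ref{secmain} we state the Main Lemma and explain how it implies this case.

In Section \ref{seclin} we linearize the equation near an affine function with slope $\xi\neq0$. We deduce that $\mu_u$ decays very fast if $u$ is close to such a function while its Riesz field is close to some $q\neq\xi$. This is a nonlinear version of the collapse lemma of Jaye and Nazarov \cite{JN}.

At a typical point, the blow-ups of $u$ have constant Riesz field $q$. By analogy with \cite{JN}, we call such functions reflectionless. In Section \ref{secref} we choose an extremal value $\xi$ among the gradients of all the blow-ups, and we show that a region where a reflectionless function has this gradient must be a half-space orthogonal to $\xi-q$. Blowing up where the gradient is extremal is an idea of Alt and Caffarelli \cite{AC}. Touching balls were used for Riesz transforms by Vihtil\"a \cite{Vi}, and our analysis at the touching point follows the standard one in free boundary problems \cite{CS}.

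In Section \ref{secgraph} we construct a Lipschitz graph $\Gamma$ above which $u$ is close to having slope $\xi$. In Section \ref{secw} we replace $u$ above $\Gamma$ by a smooth approximate solution $w$, with an error which is linear in $|\mu_u|$. The theorem of Kenig and Pipher \cite{KP} applies to the operator linearized at $w$, as in the work of Lewis and Nystr\"om \cite{LN}. In Section \ref{seccontra} we use extremality. The amount by which $\nabla w$ falls short of $\xi$ is almost a nonnegative solution of this operator, and it is tiny at an interior point. So it is small on most of $\Gamma$, and this forces $\Gamma$ to contain a large piece of the set under study.

Section \ref{sectrunc} reduces the general case to the Lipschitz one. The last two sections contain the proofs of Theorems \ref{teo2} and \ref{teo3}.

% ***************************************************************************

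\section{The Main Lemma}\label{secmain}

\subsection{Statement of the Main Lemma}

\begin{mlemma}\label{mainlemma}
Fix $L,C_0,M>0$ and $a,q,\xi\in\R^{n+1}$ such that $\xi\neq0$, $|\xi-a|=M$, and $\xi-q$ is a positive multiple of $e_{n+1}$. There are $\tau,c_0>0$ with the following property. Let $u$ be $L$-Lipschitz in $B_{100}$, with $\mu=\mu_u$ a finite measure, and let $F\subset\overline B_{50}$ be compact. Suppose that:
\begin{itemize}
\item[(a)] $|u(x)-\xi\cdot x|\leq\tau$ for $x\in B_{100}$ with $x_{n+1}\geq0$, and $\dist(x,F)\leq\tau$ for $x\in H\cap B_{40}$.
\item[(b)] $|\mu|(B_{50}\setminus F)\leq\tau$.
\end{itemize}
Suppose also that, for all $y\in F$ and $0<r\leq50$:
\begin{itemize}
\item[(c)] $\Theta^{n,*}(y,|\mu|)>0$ and $|\mu|(B(y,r))\leq C_0r^n$.
\item[(d)] $\alpha_u(B(y,r),q)\leq\tau$.
\item[(e)] $|u(x)-u(z)-a\cdot(x-z)|\leq M|x-z|+\tau r$ for all $x,z\in B(y,r)$.
\end{itemize}
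Then there is a $1$-Lipschitz graph $\Gamma$ such that $\HH^n(F\cap\Gamma)\geq c_0$.
\end{mlemma}

Conditions (a) and (d) play the roles of flatness and of small oscillation of the Riesz transform in \cite{GT}. Condition (e) expresses the extremality of $\xi$.

\subsection{Reduction of the Lipschitz case to the Main Lemma}

The next lemma will be proved in Section \ref{secreduc}.

\begin{lemma}\label{lemreduc}
Let $u$ be $L$-Lipschitz in a ball, with $\mu=\mu_u$ a finite measure. Let $E$ be a Borel set on which $0<\Theta^{n,*}(\cdot,|\mu|)<\infty$, with $\mu^+(E)>0$. Then, after a rotation, there are $C_0,M,a,q,\xi$ as in the Main Lemma such that the following holds. For every $\tau>0$ there are $x$, $r$ and a compact set $F\subset r^{-1}(E-x)$ such that $u_{x,r}$ and $F$ satisfy (a)--(e).
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{teo1} for Lipschitz functions]
We may work in a ball where $\mu=\mu_u$ is finite. Suppose that $\Sigma(u)$ is not $n$-rectifiable. By Section \ref{secdens}, it contains a purely $n$-unrectifiable Borel set $E$ on which the upper density is finite, with $|\mu|(E)>0$. Replacing $u$ by $-u$ and $\Phi$ by $\Phi(-\,\cdot)$ if necessary, we may assume $\mu^+(E)>0$. Lemma \ref{lemreduc} and the Main Lemma show that $E$ meets a Lipschitz graph in positive $\HH^n$ measure, which is a contradiction.
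\end{proof}

% ***************************************************************************

\section{The Linearization Lemma}\label{seclin}

In this section $L$ and $\xi\neq0$ are fixed. We also fix $\vphi\in C_c^\infty(B_{1/2})$ with $0\leq\vphi\leq1$ and $\vphi=1$ on $B_{1/4}$. It is essential that the errors in the next lemma are linear in $m$.

\begin{lemma}[Linearization Lemma]\label{lemlin}
There is $\ve_0\in(0,1)$ such that the following holds. Let $u$ be $L$-Lipschitz in $B_1$, with $\mu=\mu_u$ a measure and $m=|\mu|(B_1)<\infty$. Let $\ell$ be affine, with $|\nabla\ell-\xi|\leq|\xi|/2$, and suppose that $|u-\ell|\leq\ve\leq\ve_0$ in $B_1$. Then
\begin{equation}\label{eqforce}
\biggl|\int\vphi\,(\RR_u-\nabla\ell)\,d\mu\biggr|\lesssim\ve m.
\end{equation}
Further, there is $w\in C^\infty(B_{1/4})$ such that, for every $k\geq0$ and with all norms taken on $B_{1/4}$,
\begin{equation}\label{eqwloc}
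\|w-\ell\|_{C^k}\lesssim_k\ve,\qquad\|\mu_w\|_{C^k}\lesssim_km,\qquad\|u-w\|_{L^1}\lesssim m.
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be the solution in $B_1$ such that $z=u-h\in W^{1,p}_0(B_1)$. By comparison $|h-\ell|\leq\ve$, and so $|z|\leq2\ve$. By \eqref{eqreg} and interpolation, $|\nabla h-\nabla\ell|\leq|\xi|/4$ in $B_{3/4}$ if $\ve_0$ is small. Then $h-\ell$ solves a uniformly elliptic linear equation with H\"older coefficients in $B_{3/4}$, and Schauder estimates give $\|h-\ell\|_{C^k(B_{2/3})}\lesssim_k\ve$. In $B_{2/3}$ we have $|\nabla u|+|\nabla h|\approx1$. Thus \eqref{eqmon} and \eqref{eqtest} yield
\begin{equation}\label{eqen}
\int_{B_{2/3}}|\nabla z|^2\lesssim\ve m.
\end{equation}
Put $\mathbb A=D^2\Phi(\nabla h)$. The maps $A$ and $T$ are locally bounded and are smooth away from $0$. Hence, in $B_{2/3}$,
$$A(\nabla u)=A(\nabla h)+\mathbb A\nabla z+G_1,\qquad T(\nabla u)=T(\nabla h)+DT(\nabla h)\nabla z+G_2,$$
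with $|G_1|+|G_2|\lesssim|\nabla z|^2$. In particular,
\begin{equation}\label{eqz}
\dv(\mathbb A\nabla z)=\mu-\dv G_1.
\end{equation}

By \eqref{eqnoether}, $\dv T(\nabla h)=0$. Applying \eqref{eqnoether} to $h+tz$ and differentiating at $t=0$, we also get
$$\dv\bigl(DT(\nabla h)\nabla z\bigr)=-\dv(\mathbb A\nabla z)\,\nabla h,$$
first for smooth $z$ and then, in the sense of distributions, for Lipschitz $z$. Therefore
$$\RR_u\,\mu=(\mu-\dv G_1)\nabla h-\dv G_2.$$
We test this with $\vphi$. Then \eqref{eqforce} follows from \eqref{eqen} and the bound $|\nabla h-\nabla\ell|\lesssim\ve$.

Now let $z_0$ solve $\dv(\mathbb A\nabla z_0)=0$ in $B_{1/2}$, with $z-z_0\in W_0^{1,2}(B_{1/2})$, and set $w=h+z_0$. We have $|z_0|\leq2\ve$ and $\|\nabla z_0\|_2^2\lesssim\ve m$. By interior estimates,
$$\|z_0\|_{C^k(B_{1/4})}\lesssim_k\ve,\qquad\|\nabla z_0\|_{C^k(B_{1/4})}^2\lesssim_k\ve m.$$
This gives the first bound in \eqref{eqwloc}. It also gives the second one, because
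$$\mu_w=\dv\bigl(A(\nabla h+\nabla z_0)-A(\nabla h)-\mathbb A\nabla z_0\bigr)$$
is quadratic in $\nabla z_0$. For the third one, let $|g|\leq1$ and solve $\dv(\mathbb A\nabla\eta)=g$ in $B_{1/2}$ with zero boundary values. Then $|\eta|+|\nabla\eta|\lesssim1$, and by \eqref{eqz},
$$\int_{B_{1/2}}g\,(z-z_0)=-\int_{B_{1/2}}\mathbb A\nabla z\cdot\nabla\eta=\int_{B_{1/2}}\eta\,d\mu+\int_{B_{1/2}}G_1\cdot\nabla\eta\lesssim m.$$
Since $u-w=z-z_0$, we are done.
\end{proof}

\begin{lemma}\label{lemcollapse}
Fix also $C_0$ and $q\neq\xi$. There is $\ve_1>0$ with the following property. Let $u$ be $L$-Lipschitz in $B(y,r)$, with $\mu=\mu_u$ a measure and $|\mu|(B(y,r))\leq C_0r^n$. Suppose that
$$\beta_u(B(y,r))\leq\ve_1\quad\mbox{ and }\quad\alpha_u(B(y,\rho),q)\leq\ve_1\mbox{ for all $0<\rho\leq r$.}$$
Then $|\mu|(B(y,\rho))=O(\rho^{n+2})$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Assume $y=0$ and $r=1$. Put $m(\rho)=\rho^{-n}|\mu|(B_\rho)$ and $d_0=\frac12\min(|\xi|,|\xi-q|)$. Suppose that $|u-\ell|\leq\ve\rho$ in $B_\rho$, where $\ve\leq\ve_0$ and $\ell$ is affine with $|\nabla\ell-\xi|\leq d_0$. We apply Lemma \ref{lemlin} in $B_\rho$. In \eqref{eqforce} we may replace $\RR_u$ by $q$ and $\mu$ by $|\mu|$, at the cost of an error $C\ve_1m(\rho)$. Since $|q-\nabla\ell|\geq d_0$, for $0<\lambda\leq1/4$ we get
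\begin{equation}\label{eqit1}
m(\lambda\rho)\leq C_1\lambda^{-n}(\ve+\ve_1)\,m(\rho).
\end{equation}
As $u-w$ is Lipschitz, the $L^1$ bound in \eqref{eqwloc} implies $|u-w|\lesssim m(\rho)^{1/(n+2)}\rho$. So the first order Taylor polynomial $\ell'$ of $w$ at $0$ satisfies $|\nabla\ell'-\nabla\ell|\leq C_1\ve$ and
\begin{equation}\label{eqit2}
|u-\ell'|\leq C_1\bigl(\lambda\ve+\lambda^{-1}m(\rho)^{1/(n+2)}\bigr)\lambda\rho\quad\mbox{ in $B_{\lambda\rho}$.}
\end{equation}

Fix $\lambda$ with $C_1\lambda\leq1/4$. Then fix $\ve_*\leq\ve_0$ with $2C_1\ve_*\leq\min(d_0,\lambda^{2n+2})$, and let $\rho_k=\lambda^k/4$. We claim that, if $\ve_1\leq\ve_*/4$ is small enough, there are affine functions $\ell_k$ such that
$$|u-\ell_k|\leq2^{-k}\ve_*\rho_k\mbox{ in $B_{\rho_k}$},\qquad C_1\lambda^{-1}m(\rho_k)^{1/(n+2)}\leq2^{-k-2}\ve_*,$$
with $\nabla\ell_0=\xi$ and $|\nabla\ell_{k+1}-\nabla\ell_k|\leq C_12^{-k}\ve_*$. For $k=0$ this follows from the assumptions and from \eqref{eqit1}, which gives $m(1/4)\lesssim\ve_1$. All the slopes stay within $d_0$ of $\xi$. So \eqref{eqit1} gives $m(\rho_{k+1})\leq\lambda^{n+2}m(\rho_k)$, and together with \eqref{eqit2} this yields the inductive step. In particular $m(\rho)=O(\rho^2)$.
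\end{proof}

% ***************************************************************************

\section{Reflectionless functions}\label{secref}

A Lipschitz function $v$ on $\R^{n+1}$ is called \emph{$q$-reflectionless} if $\mu_v\geq0$ and $\RR_v=q$ holds $\mu_v$-a.e. The last condition means that
\begin{equation}\label{eqrefl}
\dv T_q(\nabla v)=0,\quad\mbox{ where }\;T_q(\zeta)=\Phi(\zeta)I-(\zeta-q)\otimes A(\zeta).
\end{equation}
If $v$ is $L$-Lipschitz and $\mu_v\geq0$, then $\mu_v(B)\leq C(L)r(B)^n$ for all balls $B$. So by Lemma \ref{lemcomp}, the class of $L$-Lipschitz $q$-reflectionless functions is closed under locally uniform limits. It is also invariant under $v\mapsto v_{x,r}$.

Let $\xi\notin\{0,q\}$. For $v$ in this class, we may apply Lemma \ref{lemcollapse} at every point of a ball $B$. We obtain some $\ve_2>0$ such that
\begin{equation}\label{eqcoll}
\beta_v(2B)\leq\ve_2\quad\Longrightarrow\quad\mu_v(B)=0.
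\end{equation}

For a unit vector $\theta$, let $\phi(t)=\Phi(q+t\theta)$ and
\begin{equation}\label{eqg}
g_\theta(t)=\theta\cdot T_q(q+t\theta)\theta=\phi(t)-t\phi'(t).
\end{equation}
Since $\phi$ is strictly convex, $g_\theta$ is strictly increasing for $t\leq0$ and strictly decreasing for $t\geq0$.

\subsection{Two rigidity lemmas}

The first lemma will let us stay away from the two exceptional slopes $0$ and $q$.

\begin{lemma}\label{lemseg}
If $v$ is $q$-reflectionless and $\mu_v\neq0$, then there is $a\in\mathbb Q^{n+1}$ such that $\|\nabla v-a\|_\infty>\max(|a|,|q-a|)$.
\end{lemma}

\begin{proof}
The segment $[0,q]$ is the intersection of the closed balls with rational centers which contain it. So if the lemma fails, then $\nabla v\in[0,q]$ a.e., and necessarily $q\neq0$. Let $\theta=q/|q|$. Then $v$ depends only on $x\cdot\theta$, and $\nabla v=q+t\theta$ for some function $t\leq0$. By \eqref{eqrefl}, $g_\theta(t)$ is constant. Hence $t$ is constant and $\mu_v=0$, which is a contradiction.
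\end{proof}

\begin{lemma}\label{lemhalf}
Let $v$ be $q$-reflectionless, with $|\nabla v-a|\leq M$ a.e. Let $\xi\notin\{0,q\}$ satisfy $|\xi-a|=M$. Let $G$ be a component of the largest open set on which $\nabla v=\xi$. Then either $G=\R^{n+1}$, or $G=\{x:x\cdot(\xi-q)>t\}$ for some $t\in\R$. Moreover, $\partial G\subset\supp\mu_v$.
\end{lemma}

\begin{proof}
If $v$ were a solution near some point of $\partial G$, then Lemma \ref{lemmax} would give $\nabla v=\xi$ near that point. So $\partial G\subset\supp\mu_v$.

Suppose that $G\neq\R^{n+1}$. Let $y\in G$, let $x_0$ be a point of $\partial G$ nearest to $y$, and put $\theta=(x_0-y)/|x_0-y|$. We claim that $\theta=-(\xi-q)/|\xi-q|$.

The blow-ups of $v$ at $x_0$ form a compact family, which contains the blow-ups at $0$ of its members. Each member $v_1$ equals $\xi\cdot x$ on $\{x\cdot\theta\leq0\}$. Choose $v_1$ which minimizes the lower semicontinuous quantity
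$$b=\sup_{x\cdot\theta>0}\frac{v_1(x)-\xi\cdot x}{x\cdot\theta}.$$
Suppose that $v_1(x)<(\xi+b\theta)\cdot x$ somewhere in $\{x\cdot\theta>0\}$. By Lemma \ref{lemhopf}, the inequality is then strict in all of this half-space. We apply the same lemma to the unit balls in the half-space which touch its boundary near $0$. It gives $v_1(x)\leq(\xi+(b-s)\theta)\cdot x$ for small $x$ with $x\cdot\theta>0$, where $s>0$. A blow-up of $v_1$ at $0$ then contradicts the minimality of $b$. Therefore
$$v_1(x)=\xi\cdot x+b\,(x\cdot\theta)_+.$$
Since $x_0\in\supp\mu_v$, \eqref{eqcoll} shows that $b\neq0$. Since $\mu_{v_1}\geq0$, we have $b>0$.

Now \eqref{eqrefl} for $v_1$ reads $T_q(\xi+b\theta)\theta=T_q(\xi)\theta$. We have $(A(\xi+b\theta)-A(\xi))\cdot\theta>0$. So the part of this identity orthogonal to $\theta$ says that $\xi=q+t\theta$ for some $t$. The part along $\theta$ says that $g_\theta(t+b)=g_\theta(t)$, which forces $t<0$. This proves the claim.

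It follows that $\dist(\cdot,\partial G)$ has the constant gradient $(\xi-q)/|\xi-q|$ in $G$, and so it coincides there with an affine function $\ell$. Then $G\subset\{\ell>0\}$ and $\partial G\subset\{\ell=0\}$, whence $G=\{\ell>0\}$.
\end{proof}

\subsection{The proof of Lemma \ref{lemreduc}}\label{secreduc}

By the differentiation theorem, for $\mu^+$-a.e.\ $y\in E$,
\begin{equation}\label{eqleb}
\lim_{r\to0}\alpha_u(B(y,r),\RR_u(y))=0.
\end{equation}
Fix such a point $y$. As its upper density is finite, Lemma \ref{lemcomp} shows that all the blow-ups $v$ of $u$ at $y$ are $\RR_u(y)$-reflectionless. As its upper density is positive, $\mu_v\neq0$ for one of them.

For $a\in\mathbb Q^{n+1}$, let $M_a(y)$ be the supremum of $\|\nabla v-a\|_\infty$ over these blow-ups. Equivalently, $M_a(y)$ is the least number for which
\begin{equation}\label{eqMa}
\lim_{r\to0}\,\frac1r\sup_{x,z\in B(y,r)}\bigl(|u(x)-u(z)-a\cdot(x-z)|-M_a(y)|x-z|\bigr)=0.
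\end{equation}
This description shows that $M_a$ is a Borel function. By Lemma \ref{lemseg} and the theorems of Lusin and Egorov, there are $a$, $C_0$, $r_0$ and a compact set $F_0\subset E$, with $|\mu|(F_0)>0$, such that:
\begin{itemize}
\item $\RR_u$ and $M_a$ are continuous on $F_0$, and $M_a>\max(|a|,|\RR_u-a|)$ there;
\item the limits \eqref{eqleb} and \eqref{eqMa} are uniform on $F_0$;
\item $|\mu|(B(y,r))\leq C_0r^n$ for $y\in F_0$ and $r\leq r_0$.
\end{itemize}
Let $x_0\in F_0$ be a $|\mu|$-density point of $F_0$, so that
\begin{equation}\label{eqdens}
|\mu|(B(x_0,r)\setminus F_0)=o(r^n).
\end{equation}
We set $q=\RR_u(x_0)$ and $M=M_a(x_0)$.

Choose blow-ups $v_j$ of $u$ at $x_0$, and points $y_j$ where $v_j$ is differentiable, so that $\nabla v_j(y_j)\to\xi$ with $|\xi-a|=M$. Then $\xi\notin\{0,q\}$. For large $j$, \eqref{eqcoll} shows that $y_j\notin\supp\mu_{v_j}$. Also $\mu_{v_j}\neq0$. Otherwise $v_j$ would be affine with slope close to $\xi$, and Lemma \ref{lemcollapse} would give $\Theta^{n,*}(x_0,|\mu|)=0$. So $\rho_j=\dist(y_j,\supp\mu_{v_j})$ is positive and finite.

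A subsequence of $(v_j)_{y_j,\rho_j}$ converges to a $q$-reflectionless function $v$ with $|\nabla v-a|\leq M$. It is a solution in $B_1$, and $\nabla v(0)=\xi$ by \eqref{eqreg}. By Lemma \ref{lemmax}, $\nabla v=\xi$ in $B_1$. On the other hand $v$ is not affine, since otherwise \eqref{eqcoll} would give $\mu_{v_j}(B(y_j,2\rho_j))=0$ for large $j$. We apply Lemma \ref{lemhalf}. After a rotation, and after replacing $v$ by some $v_{z,1}$, we find that $\xi-q$ is a positive multiple of $e_{n+1}$ and that
$$v(x)=\xi\cdot x\;\mbox{ for $x_{n+1}\geq0$},\qquad H\subset\supp\mu_v.$$

The function $v$ is a limit of rescalings of blow-ups at $x_0$. So by \eqref{eqdens} and a diagonal argument, there are $x_k\to x_0$ and $r_k\to0$ such that
$$u_{x_k,r_k}\to v\;\mbox{ uniformly in $B_{100}$},\qquad r_k^{-n}|\mu|\bigl(B(x_k,100r_k)\setminus F_0\bigr)\to0.$$
Let $F_k=r_k^{-1}(F_0-x_k)\cap\overline B_{50}$. Given $\tau$, for large $k$ the pair $u_{x_k,r_k}$, $F_k$ satisfies (b)--(e) and the first half of (a), by the properties of $F_0$. The measures associated with $u_{x_k,r_k}$ have bounded variation in $B_{100}$ and converge to $\mu_v$. Their variation in $B_{50}\setminus F_k$ tends to $0$. As $H\subset\supp\mu_v$, the second half of (a) also holds for large $k$.\qed

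% ***************************************************************************

\section{The stopping points and the graph $\Gamma$}\label{secgraph}

In this section and the next two we work under the hypotheses of the Main Lemma. The parameters $L,C_0,M,a,q,\xi$ are fixed. We will choose small constants in the order $\kappa_0$, $\kappa$, $\sigma$, $c_0$, $\tau$. By (c), (d) and Lemma \ref{lemcollapse}, if $\tau\leq\ve_1$ then
\begin{equation}\label{eqNC}
\beta_u(B(y,r))>\ve_1\quad\mbox{ for all $y\in F$ and $0<r\leq50$.}
\end{equation}
The next lemma extends this to nearby balls whose center is not higher than $y$.

\begin{keylemma}\label{keylemma}
There is $0<\kappa_0<1/10$ such that the following holds if $\tau\leq\kappa_0$. Let $y\in F$, $0<\rho\leq\kappa_0$, $|x-y|\leq8\rho$ and $x_{n+1}\leq y_{n+1}$. Then $\beta_u(B(x,\rho))>\kappa_0$.
\end{keylemma}

\begin{proof}
Otherwise there are counterexamples $u_k,y_k,x_k,\rho_k$ for $\kappa_0=1/k$. Along a subsequence, $(u_k)_{y_k,\rho_k}$ converges to a function $v$ on $\R^{n+1}$, and $(x_k-y_k)/\rho_k$ converges to a point $x$ with $x_{n+1}\leq0$. By (c), (d) and Lemma \ref{lemcomp}, $v$ is $q$-reflectionless. By (e), $|\nabla v-a|\leq M$. Also $\nabla v=\xi$ in $B(x,1)$. By Lemma \ref{lemhalf}, $\nabla v=\xi$ in the half-space above the level $-1$, which contains $B_1$. This contradicts \eqref{eqNC}.
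\end{proof}

Let $\delta(x)=\dist(x,F)$. For $x\in\overline B_{20}$ we have $\delta(x)\leq|x_{n+1}|+\tau$, by (a). For $x\in\overline B_{20}\setminus F$ we set
$$B^x=B\bigl(x,\tfrac12\delta(x)\bigr),\qquad\beta(x)=\beta_u(B^x).$$
The function $\beta$ is continuous. Given $0<\kappa\leq\kappa_0/7$, we define the compact set of stopping points and its Lipschitz envelope:
$$Z=(F\cap\overline B_{20})\cup\{x\in\overline B_{20}\setminus F:\beta(x)\geq\kappa\},\qquad\gamma(x')=\max_{z\in Z}\bigl(z_{n+1}-|x'-z'|\bigr).$$
Let $\Gamma$ be the graph of the $1$-Lipschitz function $\gamma$, and let
$$\Omega=\{x\in B_{20}:x_{n+1}>\gamma(x')\}.$$
Then $\Omega\cap F=\varnothing$ and $\beta<\kappa$ in $\Omega$.

By (a) and \eqref{eqNC}, every $y\in F$ satisfies $y_{n+1}\leq2\tau/\ve_1$. Let $x\in\overline B_{20}$ with $x_{n+1}>\kappa_0$. For small $\tau$ we have $\delta(x)\geq\kappa_0/2$, and $B^x$ lies above $H$. Thus
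\begin{equation}\label{eqtop}
\beta(x)\leq8\tau/\kappa_0<\kappa\quad\mbox{ if $x_{n+1}>\kappa_0$.}
\end{equation}
Hence $\gamma\leq\kappa_0$. By (a), also $\gamma(x')\geq-2\tau\geq-\kappa_0$ for $|x'|\leq19$.

\begin{lemma}\label{lemshadow}
For each $x\in\Gamma\setminus F$ with $|x'|\leq1$, there is $z\in\Gamma\setminus F$ such that $|z'|\leq6/5$, $\beta(z)=\kappa$ and $|x-z|<3\delta(z)$.
\end{lemma}

\begin{proof}
Let $z\in Z$ attain the maximum in the definition of $\gamma(x')$, and put
$$t=|x'-z'|=z_{n+1}-x_{n+1}\leq2\kappa_0.$$
Since $z_{n+1}\leq\gamma(z')\leq\gamma(x')+t=z_{n+1}$, we have $z\in\Gamma$. It suffices to show that $\delta(z)>t/2$. Indeed, then $|x-z|=\sqrt2\,t<3\delta(z)$, and $z$ belongs both to $Z\setminus F$ and to $\overline\Omega$, so that $\beta(z)=\kappa$.

The inequality is clear if $t=0$. Suppose that $t>0$ and that some $y\in F$ satisfies $|y-z|\leq t/2$. Let $\wt x=x+\frac t2e_{n+1}$ and $\rho=t/4$. Then
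$$\overline B(\wt x,\rho)\subset\Omega,\qquad\wt x_{n+1}\leq y_{n+1},\qquad|\wt x-y|\leq8\rho.$$
Any two points of $B(\wt x,\rho)$ can be joined along a segment by finitely many steps $x_i\to x_{i+1}$ of length $\delta(x_i)/2$, the last one possibly shorter. In each step, $u-\xi\cdot x$ changes by at most $\kappa\delta(x_i)/2$. As $\delta\leq9\rho$ on the ball, we get $\beta_u(B(\wt x,\rho))\leq7\kappa\leq\kappa_0$. This contradicts the Key Lemma.
\end{proof}

% ***************************************************************************

\section{The approximating function $w$}\label{secw}

\subsection{Construction of $w$}

The measure $\mu$ need not vanish in $\Omega$. To keep track of it, for $x\in B_{10}\setminus F$ we set
$$m(x)=\frac{|\mu|\bigl(B(x,\frac34\delta(x))\bigr)}{\delta(x)^n},\qquad d\lambda(x)=\frac{m(x)}{\delta(x)}\,dx.$$
By (c), $m\lesssim1$. We also have
\begin{equation}\label{eqlambda}
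\lambda(B_{10})\lesssim\tau,\qquad\lambda(B(x,r))\lesssim r^n\quad\mbox{ for all $x\in B_{10}$, $r>0$.}
\end{equation}
To see this, note that if $y\in B(x,\frac34\delta(x))$, then $\delta(x)\approx\delta(y)$ and $|x-y|\leq3\delta(y)$. So the first estimate follows from Fubini and (b). For the second one we may assume $r\leq1$. If $\delta(x)\geq2r$, then $m/\delta\lesssim1/r$ on $B(x,r)$. Otherwise, Fubini and (c) give $\lambda(B(x,r))\lesssim|\mu|(B(x,4r))\lesssim r^n$.

By Vitali's covering theorem there are points $y_j\in\Omega\cap B_{15}$ such that, with $\delta_j=\delta(y_j)$, the balls $B(y_j,\delta_j/1000)$ are disjoint and the balls $B(y_j,\delta_j/200)$ cover $\Omega\cap B_{15}$. Take smooth functions $\vphi_j$ supported in $B(y_j,\delta_j/100)$, with $|\nabla^k\vphi_j|\lesssim_k\delta_j^{-k}$, whose sum is $1$ in a neighborhood of
$$\Omega'=(\overline\Omega\cap B_{10})\setminus F.$$
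Their supports have bounded overlap. We assume $\kappa\leq\ve_0$ and we apply the Linearization Lemma in $B^{y_j}$, with $\nabla\ell=\xi$ and $\ve=\beta(y_j)$. We obtain functions $w_j$ on $B(y_j,\delta_j/8)$, and we define
$$w=\sum_j\vphi_jw_j,\qquad f=\dv A(\nabla w).$$

\begin{lemma}\label{lemw}
If $\kappa$ is small enough, then in $\Omega'$ we have
\begin{equation}\label{eqw}
|\nabla w-\xi|+\delta\,|D^2w|\lesssim\kappa,\qquad\delta\,|f|+\delta^2|\nabla f|\lesssim m,
\end{equation}
and $|\nabla w-\nabla w_j|\lesssim m$ on $\Omega'\cap\supp\vphi_j$. Also, $|\nabla w(e_{n+1})-\xi|\lesssim\tau$.
\end{lemma}

\begin{proof}
Fix $x\in\Omega'$ and rescale so that $\delta(x)=1$. Let $i,j$ be indices with $x\in\supp\vphi_i\cap\supp\vphi_j$. Then $B^{y_j}\subset B(x,\frac34)$ and $w_j$ is defined on $B(x,\frac1{10})$, and the same is true for $i$. By \eqref{eqwloc}, on $B(x,\frac1{10})$ we have
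$$\|w_i-w_j\|_{C^3}\lesssim\beta(y_i)+\beta(y_j),\qquad\|w_i-w_j\|_{L^1}\lesssim m(x).$$
Moreover, $w_i-w_j$ solves a uniformly elliptic linear equation with uniformly smooth coefficients and right hand side $\mu_{w_i}-\mu_{w_j}$, which is $O(m(x))$ in every $C^k$. By interior estimates, the derivatives of $w_i-w_j$ of order at most $3$ are $O(m(x))$ at $x$. Now write $w=w_j+\sum_i\vphi_i(w_i-w_j)$ and use \eqref{eqwloc} for $w_j$. For the last assertion use also \eqref{eqtop}.
\end{proof}

\subsection{A square function estimate}

Fix a nonnegative function $\varrho\in C_c^\infty(\R^n)$, supported in the unit ball, with integral $1$. For any Lipschitz function $\gamma$ on $\R^n$, put
$$\wt\gamma(x',t)=\int\gamma(x'+ty)\varrho(y)\,dy.$$
Then $|\nabla\wt\gamma|\lesssim\|\nabla\gamma\|_\infty$, and by Littlewood--Paley theory
\begin{equation}\label{eqLP}
\int_B|D^2\wt\gamma|^2\,|t|\,dx'dt\lesssim\|\nabla\gamma\|_\infty^2\,r(B)^n\quad\mbox{ for all balls $B$ centered on $\{t=0\}$.}
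\end{equation}
We state the next lemma in general form, since it will be used again in Section \ref{secremov}. The integration by parts in its proof is taken from the linear theory (see \cite{KP}, \cite{DPP}).

\begin{lemma}\label{lemsq}
Suppose that $\Phi$ is smooth near $\xi$ and $D^2\Phi(\xi)>0$. There are $K_0>0$ and $C_2=C_2(n)$ such that the following holds. Let $\Gamma$ be a $1$-Lipschitz graph, $d_\Gamma=\dist(\cdot,\Gamma)$, and $B$ a ball centered on $\Gamma$. Denote by $B_+$ the part of $B$ above $\Gamma$. If $w\in C^2((C_2B)_+)$, $|\nabla w-\xi|\leq K\leq K_0$ and $f=\dv A(\nabla w)$, then
$$\int_{B_+}|D^2w|^2d_\Gamma\lesssim K^2r(B)^n+\int_{(C_2B)_+}\bigl(f^2d_\Gamma+K|f|\bigr).$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph of $\gamma$ and let $r=r(B)$. The map $\Psi(x',t)=(x',2t+\wt\gamma(x',t))$ is bi-Lipschitz from $\{t>0\}$ onto the region above $\Gamma$, and $d_\Gamma\circ\Psi\approx t$. Take a smooth function $0\leq\chi\leq1$ which equals $1$ on $\Psi^{-1}(B_+)$, is supported in a ball of radius $Cr$, and satisfies $|\nabla\chi|\lesssim1/r$. For $s>0$ put $t_s=(t-s)_+$ and
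$$S=\int\chi^2t_s\,|D^2w\circ\Psi|^2<\infty,\qquad I=\int_{(C_2B)_+}\bigl(f^2d_\Gamma+K|f|\bigr).$$
The matrix $\mathbb A=(\det D\Psi)\,D\Psi^{-1}\,(D^2\Phi(\nabla w)\circ\Psi)\,D\Psi^{-T}$ is symmetric and uniformly elliptic. By \eqref{eqLP},
\begin{equation}\label{eqAA}
\int t_s\bigl(\chi^2|\nabla\mathbb A|^2+|\nabla\chi|^2\bigr)\lesssim S+r^n.
\end{equation}

Let $v=(\partial_kw-\xi_k)\circ\Psi$, so that $|v|\leq K$. Differentiating the equation for $w$ gives
$$\int\mathbb A\nabla v\cdot\nabla\eta=\int f\,\partial_k(\eta\circ\Psi^{-1})$$
for Lipschitz test functions $\eta$. We take $\eta=v\chi^2t_s/\mathfrak a$, where $\mathfrak a=\mathbb A_{n+1,n+1}$. By Cauchy--Schwarz and \eqref{eqAA}, the right hand side is at most $CI+CI^{1/2}(S+K^2r^n)^{1/2}$. With $b=\mathbb Ae_{n+1}/\mathfrak a$, the left hand side equals
$$\int\frac{\chi^2t_s}{\mathfrak a}\,\mathbb A\nabla v\cdot\nabla v+\int t_sv\,\mathbb A\nabla v\cdot\nabla\frac{\chi^2}{\mathfrak a}+\frac12\sum_{j=1}^{n+1}\int_{t>s}\chi^2b_j\,\partial_j(v^2).$$
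Since $b_{n+1}=1$, the term with $j=n+1$ is $O(K^2r^n)$. For $j\leq n$ we write $1=\partial_tt_s$ and integrate by parts:
$$\int_{t>s}\chi^2b_j\,\partial_j(v^2)=\int t_s\bigl(\partial_j(\chi^2b_j)\,\partial_t(v^2)-\partial_t(\chi^2b_j)\,\partial_j(v^2)\bigr).$$
By \eqref{eqAA}, these terms and the second integral are $O(KS^{1/2}(S+r^n)^{1/2})$. Summing over $k$, we obtain
$$S\lesssim KS^{1/2}(S+r^n)^{1/2}+K^2r^n+I+I^{1/2}(S+K^2r^n)^{1/2}.$$
For $K_0$ small this gives $S\lesssim K^2r^n+I$. It remains to let $s\to0$.
\end{proof}

\subsection{The linearized operator}

We now fix $\kappa$ so small that Lemma \ref{lemsq} applies to our function $w$. Consider the bounded Lipschitz domain
$$\Omega_0=\{x:|x'|<2,\;\gamma(x')<x_{n+1}<2\},$$
the function $d=\dist(\cdot,\partial\Omega_0)$, and the operator
$$\LL=\dv(\mathbb A\nabla\,\cdot),\qquad\mathbb A=D^2\Phi(\nabla w).$$
In $\Omega\cap B_5$ we have $d_\Gamma\leq\delta$, and in $\Omega_0$ we have $d\leq d_\Gamma$. We claim that
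\begin{equation}\label{eqDKP}
d\,|\nabla\mathbb A|\lesssim1,\qquad\int_{B(x,r)\cap\Omega_0}|\nabla\mathbb A|^2d\lesssim r^n\quad\mbox{ for $x\in\partial\Omega_0$, $r>0$.}
\end{equation}
The first bound follows from \eqref{eqw}. For the second one it suffices to consider $r\leq c(n)$. If $d_\Gamma(x)\geq2r$, then $|D^2w|\lesssim1/r$ on $B(x,r)$ and the bound is clear. Otherwise we apply Lemma \ref{lemsq} to a ball of radius $3r$ centered on $\Gamma$ which contains $B(x,r)$. We conclude by \eqref{eqlambda}, since $f^2d_\Gamma+|f|\lesssim m/\delta$.

The theorem of Kenig and Pipher \cite{KP} states that the elliptic measure of a uniformly elliptic operator satisfying \eqref{eqDKP} in a bounded Lipschitz domain is an $A_\infty$ weight with respect to surface measure. The constants depend only on the ellipticity, the constants in \eqref{eqDKP}, and the Lipschitz character. See also \cite{HMMTZ} for this form of the hypotheses.

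Let $\omega$ and $\GG$ be the elliptic measure and the Green function of $\LL$ in $\Omega_0$ with pole at $e_{n+1}$. Then $d\omega/d\HH^n$ has norm $\lesssim1$ in $L^{p_0}(\partial\Omega_0)$ for some $p_0>1$, and for some $\vartheta>0$,
\begin{equation}\label{eqAinf}
\HH^n(S)^{1/\vartheta}\lesssim\omega(S)\les\mkern0mu sim\HH^n(S)^{\vartheta}\quad\mbox{ for all Borel sets $S\subset\partial\Omega_0$.}
\end{equation}

\begin{lemma}\label{lemgreen}
We have $\displaystyle\int_{\Omega_0}\GG\,|\nabla f|\lesssim\tau^{1-1/p_0}$.
\end{lemma}

\begin{proof}
On $B_*=B(e_{n+1},1/4)$ we have $|\nabla f|\lesssim m\lesssim\tau$, and $\int_{B_*}\GG\lesssim1$. Let $V=\chi_{\Omega_0\setminus B_*}\GG/d$. The standard comparison between the Green function and elliptic measure \cite[Section 1.3]{Ke} gives
$$V(x)\lesssim d(x)^{-n}\,\omega(B(x,2d(x))).$$
So the non-tangential maximal function of $V$ is controlled by the Hardy--Littlewood maximal function of $d\omega/d\HH^n$, and its $L^{p_0}$ norm is $\lesssim1$. By \eqref{eqlambda} and Carleson's embedding theorem, $\|V\|_{L^{p_0}(\lambda)}\lesssim1$. Finally, by \eqref{eqw} and H\"older's inequality,
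$$\int_{\Omega_0\setminus B_*}\GG\,|\nabla f|\lesssim\int V\,d\lambda\lesssim\tau^{1-1/p_0}.\qedhere$$
\end{proof}

% ***************************************************************************

\section{Proof of the Main Lemma by contradiction}\label{seccontra}

\subsection{The deficit}

On $\overline\Omega_0\setminus F$ we define
$$D=(\xi-a)\cdot(\xi-\nabla w).$$
By Lemma \ref{lemw},
\begin{equation}\label{eqD}
|D|+\delta\,|\nabla D|\leq C_3,\qquad|D(e_{n+1})|\lesssim\tau,\qquad|\LL D|\leq M|\nabla f|.
\end{equation}

First we discard the boundary points which are close to a large amount of mass outside $F$. Let
$$\HD=\partial\Omega_0\cap\bigcup\bigl\{B(x,3\delta(x)):x\in\partial\Omega_0\setminus F,\;m(x)>\tau^{1/2}\bigr\}.$$
By (b), a disjoint family of these balls satisfies $\sum\delta(x)^n\leq\tau^{1/2}$. So by Vitali's theorem,
\begin{equation}\label{eqHD}
\HH^n(\HD)\lesssim\tau^{1/2}.
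\end{equation}

\begin{lemma}\label{lemdef}
There is $\sigma>0$ with the following property. For each $s>0$, if $\tau$ is small enough, then every $x\in\partial\Omega_0\setminus(F\cup\HD)$ satisfies $D(x)\geq-s$. If moreover $\beta(x)=\kappa$, then $D(x)\geq2\sigma$.
\end{lemma}

\begin{proof}
Consider a sequence of pairs $u_k,F_k$ with $\tau=\tau_k\to0$, and points $x_k$ as in the statement. Along a subsequence, $(u_k)_{x_k,\delta(x_k)}$ converges uniformly in $B_{3/4}$ to some function $v$. Since $m(x_k)\leq\tau_k^{1/2}$, $v$ is a solution in $B_{3/4}$. Applying (e) at a point of $F_k$ nearest to $x_k$, we get $|\nabla v-a|\leq M$.

For each $k$, choose $j$ with $x_k\in\supp\vphi_j$ and rescale $w_j$ in the same way as $u_k$. By \eqref{eqwloc}, the resulting functions are bounded in $C^2(B_{1/10})$ and converge to $v$ in $L^1(B_{1/10})$. Together with Lemma \ref{lemw}, this gives
$$D(x_k)\to(\xi-a)\cdot(\xi-\nabla v(0))\geq0.$$
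If the limit vanishes, then $\nabla v(0)=\xi$. In that case $\nabla v\equiv\xi$ by Lemma \ref{lemmax}, and thus $\beta(x_k)\to0$. As $\kappa$ is fixed, both assertions follow.
\end{proof}

\subsection{The contradiction}

Suppose that $\HH^n(F\cap\Gamma)<c_0$. By \eqref{eqHD}, if $c_0$ and $\tau$ are small, the set
$$\Gamma_1=\{x\in\Gamma:|x'|\leq1\}\setminus(F\cup\HD)$$
satisfies $\HH^n(\Gamma_1)\gtrsim1$. Let
$$S=\{x\in\partial\Omega_0\setminus F:D(x)\geq\sigma\}.$$
Given $x\in\Gamma_1$, let $z$ be the point from Lemma \ref{lemshadow}. Since $x\notin\HD$, we have $m(z)\leq\tau^{1/2}$. This inequality is the only consequence of the condition $z\notin\HD$ used in the proof of Lemma \ref{lemdef}, and so that proof gives $D(z)\geq2\sigma$. By \eqref{eqD}, $\Gamma\cap B(z,c\sigma\delta(z))\subset S$ for some small $c>0$. The balls $B(z,3\delta(z))$ cover $\Gamma_1$, and thus Vitali's theorem yields $\HH^n(S)\gtrsim\sigma^n$. By \eqref{eqAinf},
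$$\omega(S)\geq c_1>0,$$
with $c_1$ independent of $c_0$ and $\tau$.

Let $P$ be the Green potential of $M|\nabla f|$ for $\LL$ in $\Omega_0$. By \eqref{eqD}, $D+P$ is a supersolution of $\LL$ which is bounded below. Define $D_*=D$ on $\partial\Omega_0\setminus F$, and $D_*=-C_3$ on $\partial\Omega_0\cap F$, which is a subset of $F\cap\Gamma$. The lower limit of $D+P$ at each boundary point is at least $D_*$. So the minimum principle, \eqref{eqD} and Lemma \ref{lemgreen} give
$$\int D_*\,d\omega\leq D(e_{n+1})+P(e_{n+1})\lesssim\tau^{1-1/p_0}.$$
On the other hand, by Lemma \ref{lemdef} with $s=c_1\sigma/4$, \eqref{eqAinf} and \eqref{eqHD},
$$\int D_*\,d\omega\geq c_1\sigma-s-C_3\,\omega\bigl((F\cap\Gamma)\cup\HD\bigr)\geq\frac34c_1\sigma-C(c_0+\tau^{1/2})^\vartheta.$$
These two estimates are incompatible if first $c_0$ and then $\tau$ are chosen small enough. The Main Lemma is proved.\qed

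% ***************************************************************************

\section{The Lipschitz truncation}\label{sectrunc}

To treat general functions, we need a Lipschitz truncation of $u$ for which $\dv A(\nabla\,\cdot)$ is still a measure. We obtain it by solving an equation with absorption. The argument combines the Keller--Osserman bound with the $L^1$ estimate of Brezis and Strauss \cite{BS}.

\begin{lemma}\label{lemtrunc}
Let $u\in W^{1,p}(B)\cap L^\infty(B)$, with $\mu_u$ a finite measure. Let $F\subset\frac14B$ be a compact set which contains the center of $B$, with $\HH^n(F)<\infty$, and let $\delta=\dist(\cdot,F)$. Suppose that $\osc_{B(x,\delta(x))}u\leq L\delta(x)$ for all $x\in\frac12B\setminus F$. Then there is a Lipschitz function $\wt u$ on $\frac12B$ such that $\mu_{\wt u}$ is a measure,
$$|\wt u-u|\lesssim_L\delta\quad\mbox{ and }\quad\int_{\frac12B}\frac{|\wt u-u|^p}{\delta^{p+1}}<\infty.$$
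\end{lemma}

\begin{proof}
Let $\wt u$ minimize
$$\int_B\Phi(\nabla v)+\frac1{p+1}\int_B\frac{|v-u|^{p+1}}{\delta^{p+1}}\quad\mbox{ over $v\in u+W_0^{1,p}(B)$.}$$
By truncation, $\wt u$ is bounded. Put $z=\wt u-u$. In $B\setminus F$ we have
$$\mu_{\wt u}=g:=\delta^{-p-1}|z|^{p-1}z.$$
Let $z_s=\max(-s,\min(z,s))$. As $|z_s|\leq|z|$, this is an admissible variation, and so $\int A(\nabla\wt u)\cdot\nabla z_s+\int gz_s=0$. By \eqref{eqmon} and \eqref{eqtest},
$$\int gz_s\leq-\int A(\nabla u)\cdot\nabla z_s\leq s\,|\mu_u|(B).$$
Dividing by $s$ and letting $s\to0$, we find that $g\in L^1(B)$.

Now fix $x\in\frac12B\setminus F$ and rescale $B(x,\delta(x)/2)$ to $B_1$. After subtracting a constant from $u$ and $\wt u$, we have $1\leq\delta\leq3$ and $|u|\leq2L$ in $B_1$. The function $v=(\wt u-2L)_+$ is a subsolution, and $g\gtrsim v^p$ where $v>0$. Let $\chi$ be a cutoff in $B_1$ which equals $1$ on $B_{3/4}$, and let $k=p(p+1)$. Testing the equation with $\chi^kv$ and using the inequalities of Young and H\"older, we get
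$$\int\chi^kv^{p+1}\lesssim\int\chi^{k-p}v^p\lesssim\biggl(\int\chi^kv^{p+1}\biggr)^{p/(p+1)}.$$
So $\|v\|_{L^{p+1}(B_{3/4})}\lesssim1$, and the local maximum principle \cite[Chapter 3]{HKM} gives $v\lesssim1$ in $B_{1/2}$. The lower bound for $\wt u$ is analogous. Thus $|\wt u|+|g|\lesssim_L1$ in $B_{1/2}$, and $|\nabla\wt u(0)|\lesssim_L1$ by \eqref{eqreg}.

Scaling back, we obtain $|z|\lesssim_L\delta$ and $|\nabla\wt u|\lesssim_L1$ a.e.\ in $\frac12B$. Hence $\wt u$ is Lipschitz there, and $\mu_{\wt u}$ is a measure by Lemma \ref{lemcover}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teo1}]
Suppose that $\Sigma(u)$ is not $n$-rectifiable. Then it contains a compact purely $n$-unrectifiable set $F$, with $0<\HH^n(F)<\infty$, such that $\osc_{B(y,r)}u\leq Cr$ for all $y\in F$ and $r\leq r_0$. Passing to a small piece of $F$, we may apply Lemma \ref{lemtrunc}. We will show that $\HH^n$-a.e.\ point of $F$ belongs to $\Sigma(\wt u)$. This contradicts the Lipschitz case.

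By Section \ref{secdens} and the differentiation theorem, $\HH^n$-a.e.\ $y\in F$ has the following properties. The upper density of $|\mu_u|$ at $y$ is positive and finite, $y$ is a Lebesgue point of $d\mu_u/d|\mu_u|$ where this function equals $\pm1$, and
\begin{equation}\label{eqsmall}
r^{-p-1}\int_{B(y,r)}|\wt u-u|^p\leq\int_{B(y,r)}\frac{|\wt u-u|^p}{\delta^{p+1}}=o(r^n).
\end{equation}
Choose $r_k\to0$ such that $|\mu_u|(B(y,r_k))\geq cr_k^n$ and $\wt u_{y,r_k}$ converges to some $v$. The functions
$$u_k=\frac{u(y+r_k\,\cdot)-\wt u(y)}{r_k}$$
are locally bounded uniformly in $k$. By \eqref{eqtest} and the usual Caccioppoli argument, they are bounded in $W^{1,p}_{loc}$. By \eqref{eqsmall}, they converge to $v$ in $L^p_{loc}$. Lemma \ref{lemcomp} applied to $u_k$ shows that $\mu_v\neq0$. The same lemma applied to $\wt u_{y,r_k}$ then shows that $\Theta^{n,*}(y,|\mu_{\wt u}|)>0$.
\end{proof}

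% ***************************************************************************

\section{Removable sets}\label{secremov}

In this section we prove Theorem \ref{teo2}.

\subsection{Purely unrectifiable sets are removable}

Let $E$ be purely $n$-unrectifiable, and let $u$ be an $L$-Lipschitz function in $U$ which is a solution in $U\setminus E$. If $\Phi$ is smooth with $D^2\Phi>0$, we may subtract an affine function from it and modify it outside $B_{L+1}$, so that \eqref{eqphi} holds with $p=2$. Thus we may assume \eqref{eqphi} in all cases.

By Lemma \ref{lemcover}, $\mu_u=f\,\HH^n|_E$ with $f$ bounded. By Section \ref{secdens}, $|\mu_u|$ is concentrated on $E\cap\Sigma(u)$. This set is $\HH^n$-null by Theorem \ref{teo1}, and so $\mu_u=0$.

\subsection{An equation which bounds its own gradient}

Suppose now that $E$ is not purely $n$-unrectifiable. We will construct a function $u$, with gradient close to a fixed vector $\xi\neq0$, such that $\mu_u$ is a nonzero measure supported on $E$. We replace $\Phi$ by $\Phi(\xi+\cdot)$ minus an affine function, make a linear change of variables, and modify $\Phi$ away from $0$. In this way we may assume that $\Phi$ is smooth and
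$$A(0)=0,\qquad D^2\Phi(0)=I,\qquad\tfrac12I\leq D^2\Phi\leq2I.$$
We then need $|\nabla u|\leq K$ for some small constant $K$. The implicit constants below do not depend on $K$.

The set $E$ meets a $C^1$ hypersurface in positive measure. We zoom in at a density point and rotate. Then $E$ contains $E_0=\{(x',\gamma(x')):x'\in P\}$, where $\gamma\in C^1(\R^n)$, $\gamma(0)=0$, $|\nabla\gamma|\leq K$, and $P$ is a compact set which fills at least half of the unit ball of $\R^n$. Fix $R\geq10C_2$ with $E\subset B_R$.

Let $\psi:\R^{n+1}\to[0,1]$ be smooth, with $\psi(\zeta)=1$ for $|\zeta|\leq K/2$ and $\psi(\zeta)=0$ for $|\zeta|\geq K$. For $k\geq1$, put
$$g_k(x)=\bigl(1-k\dist(x',P)\bigr)_+\;k\,\bigl(1-k|x_{n+1}-\gamma(x')|\bigr)_+.$$
For a small $\ve>0$, we consider the problem
\begin{equation}\label{eqfeed}
\dv A(\nabla u_k)=f_k:=\ve\,\psi(\nabla u_k)\,g_k,\qquad u_k\in W_0^{1,2}(B_{2R}).
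\end{equation}
It has a solution by Schauder's fixed point theorem. Indeed, given a continuous vector field $V$ on $\supp g_k$, solve the problem with right hand side $\ve\psi(V)g_k$ and restrict the gradient of the solution to $\supp g_k$. This map is continuous, and it has precompact range by \eqref{eqreg}. As $f_k$ is H\"older continuous, $u_k\in C^2(B_{2R})$.

The integral of $g_k$ along each vertical line is at most $1$. So testing \eqref{eqfeed} with $u_k$ gives $\|\nabla u_k\|_2^2\lesssim\ve\|\nabla u_k\|_1$. Therefore we can fix $\ve\leq K^2$, independent of $k$, so that
\begin{equation}\label{eqL2}
\|\nabla u_k\|_{L^2(B_{2R})}\leq K^2.
\end{equation}
Near $\partial B_R$ the function $u_k$ is a solution, and thus $|\nabla u_k|\leq CK^2<K$ on $\partial B_R$. It is also a solution in the open set $\{|\nabla u_k|>K\}$, by the choice of $\psi$. The maximum principle for the directional derivatives of $u_k$ then implies
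\begin{equation}\label{eqK}
|\nabla u_k|\leq K\quad\mbox{ in $B_R$.}
\end{equation}
It remains to check that the factor $\psi(\nabla u_k)$ does not remove all the mass.

\subsection{A trace estimate}

\begin{lemma}\label{lemtrace}
For $|s|\leq1/k$, we have $\displaystyle\int_P|\nabla u_k(x',\gamma(x')+s)|^2\,dx'\lesssim K^4$.
\end{lemma}

\begin{proof}
The map $\Psi(x',t)=(x',s+t+\wt\gamma(x',t))$ is a $C^1$ diffeomorphism of $\R^{n+1}$, with $|D\Psi-I|\lesssim K$. Let $J=\det D\Psi$, $v=u_k\circ\Psi$ and
$$Q=J\,D\Psi^{-1}\bigl(A(\nabla u_k)\circ\Psi\bigr)-D\Psi^T(\nabla u_k\circ\Psi).$$
Then $\Delta v=J\,(f_k\circ\Psi)-\dv Q$. By \eqref{eqK} and the normalization of $\Phi$, in $B_3$ we have
$$|Q|\lesssim K^2,\qquad|\nabla Q|\lesssim K\bigl(|D^2u_k\circ\Psi|+|D^2\Psi|\bigr).$$
The function $f_k\circ\Psi$ is bounded by $\ve k$ and vanishes unless $|t|\lesssim1/k$. We apply Lemma \ref{lemsq} to $u_k$ on both sides of the graph of $\gamma+s$. Using also \eqref{eqLP}, we get
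$$\int_{B_3}|\nabla Q|^2|t|\lesssim K^2(K^2+\ve^2+K\ve)\lesssim K^4.$$

Let $\chi\in C_c^\infty(B_3)$ equal $1$ on $B_2$, and let $\bar v$ be the mean of $v$ on $B_3$. Put $V=\chi(v-\bar v)$ and $W=\chi Q$. Then $\Delta V=h-\dv W$, where
$$h=\chi J\,(f_k\circ\Psi)+\nabla\chi\cdot Q+2\nabla\chi\cdot\nabla v+(v-\bar v)\Delta\chi.$$
By the preceding estimates and \eqref{eqL2},
\begin{equation}\label{eqnorms}
\int\|h(\cdot,t)\|_2\,dt+\|W(\cdot,0)\|_2+\biggl(\int|\nabla W|^2|t|\biggr)^{1/2}\lesssim K^2.
\end{equation}
We take the Fourier transform in $x'$, with dual variable $\zeta$. The operator $\partial_t^2-|\zeta|^2$ has the fundamental solution $-e^{-|\zeta||t|}/(2|\zeta|)$. Hence
$$|\wh{\nabla V}(\zeta,0)|\lesssim\int|\wh h(\zeta,t)|\,dt+|\wh W(\zeta,0)|+\sum_\pm|\zeta|\,\biggl|\int_0^\infty e^{-|\zeta|t}\,\wh W(\zeta,\pm t)\,dt\biggr|.$$
In the last integrals we write $1=\partial_tt$ and integrate by parts. By Cauchy--Schwarz, each of the last two terms is at most
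$$\biggl(\int\bigl(|\zeta|^2|\wh W|^2+|\partial_t\wh W|^2\bigr)\,|t|\,dt\biggr)^{1/2}.$$
Plancherel's theorem and \eqref{eqnorms} now give $\|\nabla V(\cdot,0)\|_2\lesssim K^2$, which proves the lemma.
\end{proof}

By Lemma \ref{lemtrace} and Chebyshev's inequality, for each $|s|\leq1/k$ we have $\psi(\nabla u_k(x',\gamma(x')+s))=1$ for all $x'\in P$ outside a set of measure $CK^2$. So if $K$ was chosen small enough, then $\int f_k\geq\ve\,\HH^n(P)/2$ for all $k$. By \eqref{eqK}, a subsequence of $u_k-u_k(0)$ converges in $B_R$ to a $K$-Lipschitz function $u$. By Lemma \ref{lemcomp}, $\mu_u$ is the weak limit of the $f_k$, and thus it is a nonzero measure supported on $E_0$. Hence $E$ is not removable, and the proof of Theorem \ref{teo2} is complete.

% ***************************************************************************

\section{The one-phase problem for $p$-harmonic measure}

Let $u$, $\mu$ and $E$ be as in Theorem \ref{teo3}. Since $u$ is locally bounded, it belongs to $W^{1,p}_{loc}$ (see \cite{HKM}). By Section \ref{secdens}, $0<\Theta^{n,*}(\cdot,\mu)<\infty$ at $\mu$-a.e.\ point of $E$. So Theorem \ref{teo3} follows from Theorem \ref{teo1} and the next lemma.

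\begin{lemma}
If $u(x)=0$ and $\Theta^{n,*}(x,\mu)<\infty$, then $x$ is a Lipschitz point of $u$.
\end{lemma}

\begin{proof}
Assume $x=0$ and $\mu(B_r)\leq C_0r^n$ for all small $r$. We allow the constants to depend on $C_0$. Put $N(r)=\sup_{B_r}u$. We will show that, for some $\eta<1$ and some small $\lambda>0$,
\begin{equation}\label{eqrec}
\frac{N(3\lambda r)}r\lesssim_\lambda1+S^\eta,\quad\mbox{ where }\;S=\frac{N(2r)}r.
\end{equation}
By iteration, this implies that $N(r)/r$ is bounded as $r\to0$.

Let $h\geq0$ be the $p$-harmonic function in $B_r$ with $z=h-u\in W_0^{1,p}(B_r)$. By \eqref{eqmon} and \eqref{eqtest},
$$\int_{B_r}(|\nabla u|+|\nabla h|)^{p-2}|\nabla z|^2\lesssim Sr^{n+1}.$$
By Caccioppoli's inequality, $\int_{B_r}|\nabla h|^p\leq\int_{B_r}|\nabla u|^p\lesssim S^pr^{n+1}$. Using H\"older's inequality when $p<2$, we deduce that
\begin{equation}\label{eqzp}
\int_{B_r}|\nabla z|^p\lesssim S^{\eta p}r^{n+1},
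\end{equation}
where $\eta=1/p$ if $p\geq2$, and $\eta=(3-p)/2$ if $p<2$.

If $p>n+1$, Morrey's inequality gives $h(0)=z(0)\lesssim S^\eta r$. Since $u\leq h$, \eqref{eqrec} follows from Harnack's inequality.

Let $p\leq n+1$. By Harnack's inequality and H\"older continuity, $|h-h(0)|\leq C\lambda^\alpha h(0)$ in $B_{3\lambda r}$. From \eqref{eqzp} and Poincar\'e's inequality we then get
\begin{equation}\label{eqsand}
(1-C\lambda^\alpha)h(0)-C_\lambda S^\eta r\leq N(\lambda r)\leq N(3\lambda r)\leq(1+C\lambda^\alpha)h(0).
\end{equation}
We now use the potential estimate of Kilpel\"ainen and Mal\'y \cite[Theorem 1.6]{KM}. It states that a $p$-superharmonic function $v\geq0$ in $B_{3\rho}$ with Riesz measure $\mu$ satisfies
$$v(0)\lesssim\inf_{B_\rho}v+\int_0^{2\rho}\biggl(\frac{\mu(B_t)}{t^{n+1-p}}\biggr)^{1/(p-1)}\frac{dt}t.$$
We take $\rho=\lambda r$ and $v=N(3\lambda r)-u$. The integral is $O(r)$, and so \eqref{eqsand} gives
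$$N(3\lambda r)\leq C\lambda^\alpha h(0)+C_\lambda(1+S^\eta)r.$$
For small $\lambda$, \eqref{eqsand} also gives $h(0)\leq2N(3\lambda r)+C_\lambda S^\eta r$. Hence the term containing $h(0)$ can be absorbed, and \eqref{eqrec} follows.
\end{proof}

% ***************************************************************************

\end{document}
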